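\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}
\renewcommand{\theTheorem}{\Alph{Theorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\def\A{{\mathbb A}}
\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\Qb{\overline{\mathbb Q}}
\def\hh{\widehat h}
\DeclareMathOperator{\lc}{lc}

\begin{document}

\title[Canonical heights of plane automorphisms]
{Transcendence of canonical heights for plane polynomial automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a polynomial automorphism of the plane with algebraic coefficients and
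dynamical degree $d\ge2$. We characterize the algebraic points whose multiplicative
canonical height is algebraic. This solves for these maps a problem of Silverman, whose
answer was known for polynomials in one variable. We also determine all $\Q$-linear
relations, modulo logarithms of algebraic numbers, between the canonical heights of $f$.

As a consequence, each positive level set of the Green function of $f$ contains at most
$2(d^2-1)$ algebraic points, and this bound is optimal.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A polynomial automorphism $f$ of the affine plane is \emph{of H\'enon type} when its
dynamical degree $d=\lim_n\deg(f^n)^{1/n}$ is larger than $1$. In that case $d$ is an
integer~\cite{FM}. When $f$ is defined over $\Qb$, the complexity of the orbit of an
algebraic point is measured by the two canonical heights
\[
\hh^{\pm}_f(p):=\lim_{n\to\infty}\frac1{d^n}\,h(f^{\pm n}(p))~,
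\]
where $h$ is the logarithmic Weil height. They were constructed by Kawaguchi~\cite{Ka}
after work of Silverman~\cite{Si}, and studied further by Ingram~\cite{In}. Their sum
$\hh_f$ vanishes exactly at the periodic points, which has made it a basic tool in problems
of unlikely intersections~\cite{DF,GZ}. This paper is about the arithmetic nature of the
non-zero values of these functions.

\smallskip

For rational maps of the projective line, Silverman asked for a characterization of the
points at which the exponential of the canonical height is algebraic,
see~\cite[Problem~1.2]{Ng}. Nguyen~\cite{Ng} gave the answer for polynomials. Unless the
polynomial is conjugate to a power map or, up to sign, to a Chebyshev polynomial, this
number is algebraic only when the orbit is bounded at all Archimedean places. His proof
deals with products of values of B\"ottcher coordinates, the study of a single value going
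back to Becker and Bergweiler~\cite{BB}. Xie~\cite[Theorem~1.13]{Xi} then described all
multiplicative relations between such values for polynomials of a given degree, and his
theorem has been applied to Lyapunov exponents in~\cite{JXZ}. These results concern
polynomials in one variable, and they rest on the theory of invariant subvarieties of split
maps initiated by Medvedev and Scanlon~\cite{MS}. We know of no counterpart to them for
automorphisms of the plane.

Our first result solves Silverman's problem for these automorphisms. No exceptional map
occurs.

\begin{Theorem}\label{tm:A}
Let $f$ be an automorphism of H\'enon type defined over a number field $K$, and let
$p\in\A^2(K)$. Then $\exp\hh^+_f(p)$ is algebraic if and only if the forward orbit of $p$
is bounded at every Archimedean place of $K$. The same holds for $\exp\hh_f(p)$ and the
full orbit.
\end{Theorem}

For instance, when $f$ and $p$ are defined over $\Z$, the number $\exp\hh^+_f(p)$ is
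transcendental unless $p$ is periodic.

\medskip

We turn to the relations between several heights. We view $\Qb$ as a subfield of $\C$, and
call a \emph{pair} the data $(f,p)$ of an automorphism of H\'enon type and of a point, both
defined over $\Qb$. Two pairs $(f,p)$ and $(g,q)$ are \emph{equivalent} when there are a
polynomial automorphism $\psi$ over $\Qb$ and integers $m,n\ge1$ such that
\[
\psi\circ f^m=g^n\circ\psi\quad\text{and}\quad\psi(p)=q~.
\]
We write $G_f(z):=\lim_n d^{-n}\log^+\|f^n(z)\|$ for the complex Green function of $f$, and
use the same notation for a polynomial in one variable.

Two integers larger than $1$ are \emph{commensurable} if they have a common power. Let
$\Lambda_d\subset\R$ be the $\Q$-vector space spanned by the numbers $\log|\alpha|$ with
$\alpha\in\Qb^*$, and by the numbers $G_P(a)$, where $a\in\Qb$ and $P\in\Qb[x]$ has degree
commensurable to $d$. It contains all canonical heights of these polynomials.

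\begin{Theorem}\label{tm:B}
Let $(f_1,p_1),\dots,(f_r,p_r)$ be pairs whose dynamical degrees are commensurable to $d$.
\begin{enumerate}
\item Suppose that $G_{f_i}(p_i)>0$ for all $i$. These $r$ numbers are linearly independent
over $\Q$ modulo $\Lambda_d$ if and only if none of the pairs is equivalent to another one,
or to the complex conjugate of another one.
\item Suppose that the forward orbit of each $p_i$ is unbounded at some Archimedean place.
The heights $\hh^+_{f_i}(p_i)$ are linearly independent over $\Q$ modulo $\Lambda_d$ if and
only if none of the pairs is equivalent to a Galois conjugate of another one.
\end{enumerate}
In both cases, two pairs that are related in this way give numbers with a rational ratio.
\end{Theorem}

The condition on the degrees always holds for $f$ and $f^{-1}$, so the theorem describes
all relations modulo $\Lambda_d$ between the values of $\hh^+_f$ and $\hh^-_f$. Suppose for
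example that $f$ and $p$ are defined over $\Q$, and that both half-orbits of $p$ are
unbounded in $\R^2$. Then $\hh^+_f(p)/\hh^-_f(p)$ is rational if and only if $p$ is fixed
by an automorphism conjugating some iterate $f^m$ to $f^{-m}$.

\medskip

The escaping set $\{G_f>0\}$ carries the holomorphic foliation defined by the form
$\partial G_f$, which was introduced by Hubbard and Oberste-Vorth~\cite{HO}. In one
variable, a positive level set of the Green function that contains one algebraic point
contains infinitely many. The situation in the plane is very different.

\begin{Theorem}\label{tm:C}
Let $f$ be an automorphism of H\'enon type defined over $\Qb$, of dynamical degree $d$.
\begin{enumerate}
\item For any $c>0$, the real hypersurface $\{G_f=c\}$ contains at most $2(d^2-1)$ points
of $\Qb^2$.
\item Each leaf of the foliation of $\{G_f>0\}$ contains at most one point of $\Qb^2$.
\item At such a point, the tangent line to the leaf is not defined over $\Qb$.
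\end{enumerate}
\end{Theorem}

The bound in (1) is attained by the map $(x,y)\mapsto(x^d-y,x)$.

\medskip

The proofs have two halves. The first one is a form of Mahler's method which is due in this
setting to Nguyen and Xie. A multiplicative relation between values of B\"ottcher functions
propagates along the orbit, and an auxiliary polynomial shows that it holds on an open
subset of the Zariski closure of that orbit (Proposition~\ref{prop:alg}). The second half is
to understand this closure, and it is here that the one-variable theory is of no help. We
replace it by two ingredients:
\begin{itemize}
\item a basis of $\C[x,y]$ whose elements grow at pairwise distinct rates along any escaping
orbit, and which turns an algebraic relation between orbits into a relation between
B\"ottcher functions;
\item a slicing argument, showing that a minimal relation of this kind involves only two
maps.
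\end{itemize}
In the slicing argument, we restrict a relation to an algebraic curve and identify its
constant at a branch at infinity. This device comes from the work of Baker and
DeMarco~\cite{BD} and of Favre and Gauthier~\cite[\S4.2]{FG} on special curves, and it is
used for H\'enon maps in~\cite{DF,GZ}. We apply it to a family of curves. The constant then
depends algebraically on the parameter, which is impossible.

\smallskip

Two questions are left open. We say nothing about maps whose degrees are not commensurable,
since a relation between them does not propagate along any orbit. Nor do we prove that a
positive height $\hh^+_f(p)$ is itself transcendental. This is the analogue of a conjecture
of Silverman which is open for polynomials~\cite[Conjecture~1.1]{Ng}. On the other hand,
Theorem~\ref{tm:A} does not need the second half of the argument, and we extend it
in~\S\ref{sec:higher} to a class of automorphisms of any dimension.

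\section{The B\"ottcher function of a H\'enon map}\label{sec:bottcher}

\subsection{Basics}\label{sec:basics}

A \emph{H\'enon map} is a composition $f=H_\nu\circ\cdots\circ H_1$, where
\[
H_j(x,y)=(P_j(x)-a_jy,\;x)~,
\]
$a_j\neq0$, and $P_j$ is monic of degree $d_j\ge2$. Its degree is $d=d_1\cdots d_\nu$. By
Friedland and Milnor~\cite{FM}, any automorphism of H\'enon type over $\Qb$ is conjugate
over $\Qb$ to a H\'enon map.

Extend $P_j$, $a_j$, $d_j$ periodically to all $j\in\Z$. We define polynomials $x_j$ and
positive rational numbers $D_j$, for $j\in\Z$, by $x_{-1}=y$, $x_0=x$, $D_0=1$ and
\begin{equation}\label{eq:rec}
x_j=P_j(x_{j-1})-a_jx_{j-2}~,\qquad D_j=d_jD_{j-1}~.
\end{equation}
Each pair $(x_j,x_{j-1})$ is a system of coordinates on $\A^2$, and we have
$x_j\circ f=x_{j+\nu}$ and $D_{j+\nu}=dD_j$. For $j\ge0$, the polynomial $x_j$ is the sum
of $x^{D_j}$ and of terms of smaller degree.

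Read backwards, \eqref{eq:rec} is a recursion of the same shape up to its leading
coefficients, and these can be made equal to $1$ by rescaling the $x_j$. Hence $f^{-1}$ is
linearly conjugate to a H\'enon map, whose sequence of polynomials is $(x_{-1-j})_j$ up to
constant factors.

\begin{lemma}\label{lem:escape}
Let $f$ be a H\'enon map over a field $K$ endowed with an absolute value, and let
$p\in K^2$. Either the forward orbit of $p$ is bounded, or there is a number $G>0$ such that
\[
\log|x_j(p)|=D_jG+o(1)\qquad\text{as } j\to\infty~.
\]
In the non-Archimedean case, the error term vanishes for large $j$.
\end{lemma}

\begin{proof}
For $R$ large enough, the inequality $|x_j|\ge\max\{R,|x_{j-1}|\}$ implies
$x_{j+1}=x_j^{d_{j+1}}(1+O(|x_j|^{-1}))$ and $|x_{j+1}|\ge2|x_j|$. If the orbit is
unbounded, this inequality holds at $p$ for some $j$, hence for all larger ones. The
sequence $D_j^{-1}\log|x_j(p)|$ then converges to some $G$, and summing the errors gives
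$\log|x_j(p)|=D_jG+O(|x_j(p)|^{-1})$. In particular $G>0$. In the non-Archimedean case
$|x_{j+1}|=|x_j|^{d_{j+1}}$ for large $j$.
\end{proof}

In the second case we say that $p$ \emph{escapes}, and the number $G$ is the value
$G_f(p)=\lim d^{-n}\log^+\|f^n(p)\|$ of the Green function. Over $\C$, this function is
continuous, and it is pluriharmonic where it is positive~\cite{HO,BS}.

Suppose that $f$ and $p$ are defined over a number field $K$. At almost every place the
whole forward orbit is integral. At a place above a prime $\ell$, the lemma shows that
$G_f(p)\in\Q\log\ell$. Decomposing $h$ into local terms, we obtain
\begin{equation}\label{eq:height}
\hh^+_f(p)=\frac1{[K:\Q]}\sum_{\sigma:K\to\C}G_{\sigma f}(\sigma p)+\log\beta~,
\end{equation}
where $\beta$ is a positive algebraic number.

\subsection{Expansion at infinity}\label{sec:expansion}

Let $f$ be a H\'enon map defined over a subfield $K$ of $\C$. We recall the construction of
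its B\"ottcher function~\cite{HO}. In the coordinates $s=1/x$ and $t=y/x$ we have
\[
s\circ f=\frac{s^d}{1+A}~,\qquad t\circ f=\frac{sB}{1+A}~,
\]
with $A,B\in K[s,t]$ and $A$ divisible by $s$. For $\rho>0$ small enough, $f$ maps the
bidisk $\Delta=\{|s|<\rho^2,\ |t|<\rho\}$ into itself, with $|A|\le\frac12$ and
$|s\circ f|\le\frac12|s|$ there. We regard $V:=\Delta\setminus\{s=0\}$ as a connected open
subset of $\C^2$. By Lemma~\ref{lem:escape}, the escaping set is the increasing union of
the open sets $f^{-n}(V)$. Put
\begin{equation}\label{eq:phi}
\varphi:=\frac us~,\qquad u:=\prod_{n\ge0}(1+A\circ f^n)^{1/d^{n+1}}~.
\end{equation}
The function $u$ is holomorphic and non-vanishing on $\Delta$, and equal to $1$ on
$\{s=0\}$. The $n$-th factor is congruent to $1$ modulo $s^{d^n}$, so \emph{the Taylor
coefficients of $u$ lie in $K$}. On $V$ we have
\[
\varphi\circ f=\varphi^d\quad\text{and}\quad\log|\varphi|=G_f~.
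\]
We keep the same $V$ and $\varphi$ when $f$ is replaced by an iterate. The B\"ottcher
function of the complex conjugate map $\bar f$ is $z\mapsto\overline{\varphi(\bar z)}$.

The same formulas, without the variable $t$, define the B\"ottcher coordinate of a monic
polynomial in one variable.

\subsection{Growth of polynomials along an orbit}

Let $f$ be a H\'enon map over a field $K$. A \emph{standard monomial} is a finite product
$\prod_{j\le0}x_j^{e_j}$, where $e_0\ge0$ and $0\le e_j<d_{j+1}$ for $j<0$. Its
\emph{weight} is $\sum e_jD_j\in\Z[1/d]$.

\begin{lemma}\label{lem:basis}
The standard monomials form a basis of $K[x,y]$, and their weights are pairwise distinct.
\end{lemma}

\begin{proof}
Solving \eqref{eq:rec} for its last term, we see by induction that for $j<0$ the polynomial
$x_j$ has a constant leading coefficient with respect to $y$, and that
$\deg_yx_{j-1}=d_{j+1}\deg_yx_j$. Since $\deg_yx_{-1}=1$, each non-negative integer is the
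degree in $y$ of exactly one standard monomial with $e_0=0$. These monomials therefore form
a basis of $K[x,y]$ over $K[x]$. For any $i<0$ we have
\[
\sum_{j\le i}e_jD_j<\sum_{j\le i}(D_{j+1}-D_j)=D_{i+1}~,
\]
so the weights are ordered like the exponents in the lexicographic order.
\end{proof}

For $Q\neq0$, let $\deg_f(Q)$ be the largest weight of a standard monomial appearing in
$Q$, and let $\lc(Q)$ be the coefficient of that monomial. We have $\deg_f(Q)>0$ unless $Q$
is constant. Up to sign, $\deg_f$ is the eigenvaluation of Favre and Jonsson~\cite{FJ}.

\begin{proposition}\label{prop:growth}
If $p$ escapes for some absolute value on $K$, then
\[
\log|Q(f^n(p))|=\deg_f(Q)\,d^n\,G_f(p)+O(1)\qquad\text{as } n\to\infty~.
\]
If $K=\C$ and $p\in V$, then $Q(f^n(p))\sim\lc(Q)\,\varphi(p)^{\deg_f(Q)d^n}$.
\end{proposition}

Note that the last exponent is an integer when $n$ is large.

\begin{proof}
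Fix $j\in\Z$. By Lemma~\ref{lem:escape} we have $\log|x_j(f^n(p))|=D_jd^nG_f(p)+o(1)$. Each
standard monomial thus grows at the rate given by its weight, and the one of largest weight
dominates all the others in $Q$.

For the second statement, choose $l$ such that $j+l\nu\ge0$. On $V$ we have
$x_{j+l\nu}=\varphi^{D_jd^l}(1+O(s))$. Evaluating at $f^{n-l}(p)$ gives
$x_j(f^n(p))\sim\varphi(p)^{D_jd^n}$, and we conclude in the same way.
\end{proof}

\begin{corollary}\label{cor:nocurve}
A complex H\'enon map has no periodic algebraic curve.
\end{corollary}

This is due to Bedford and Smillie~\cite{BS}.

\begin{proof}
An equation $Q$ of such a curve would satisfy $Q\circ f^m=cQ$ for some $m\geq 1$ and
$c\in\C^*$. The proposition then gives $d^m\deg_f(Q)=\deg_f(Q)$, so $Q$ is constant.
\end{proof}

\begin{corollary}\label{cor:dense}
Let each of $f_1,\dots,f_r$ be a complex H\'enon map or a monic polynomial in one variable,
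all of the same degree $d$. If the numbers $G_{f_i}(z_i)$ are linearly independent over
$\Q$, then the forward orbit of $(z_1,\dots,z_r)$ under the product map is Zariski dense.
\end{corollary}

\begin{proof}
In a one-dimensional factor, take the powers $x^e$, of weight $e$, as standard monomials.
The products of one standard monomial from each factor form a basis of the ring of
polynomials. Along the orbit, the product with weights $(w_1,\dots,w_r)$ has modulus
$\exp(d^n\sum w_iG_{f_i}(z_i)+O(1))$. These rates are pairwise distinct, so a non-zero
polynomial does not vanish at the $n$-th point of the orbit when $n$ is large.
\end{proof}

\subsection{The effect of a conjugacy}

\begin{proposition}\label{prop:conj}
Let $f$ be a H\'enon map over $\Qb$.
\begin{enumerate}
\item Let $\psi$ be a polynomial automorphism over $\Qb$, and $g=\psi\circ f\circ\psi^{-1}$.
There is $c\in\Q_{>0}$ such that $G_g\circ\psi=c\,G_f$ for every absolute value on $\Qb$,
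and also on $\C^2$. In particular $\hh^+_g\circ\psi=c\,\hh^+_f$.
\item Let $g$ be a H\'enon map, and suppose that $(f,p)$ and $(g,q)$ are equivalent pairs
with $p\in V_f$ and $q\in V_g$. Then $\varphi_f(p)^a=\varphi_g(q)^b$ for some positive
integers $a,b$.
\end{enumerate}
\end{proposition}

\begin{proof}
For (1), apply Proposition~\ref{prop:growth} to the two components of $\psi$, and let $c$
be the larger of their values under $\deg_f$. Both sides vanish on bounded orbits.

For (2), we may pass to iterates and assume that $\psi\circ f=g\circ\psi$ and $\psi(p)=q$.
The two maps then have the same degree $d$. With $Q=x\circ\psi$ and $c=\deg_f(Q)>0$, we get
\[
\varphi_g(q)^{d^n}\sim x(g^n(q))=Q(f^n(p))\sim\lc(Q)\,\varphi_f(p)^{cd^n}~.
\]
Choose $l$ with $cd^l\in\Z$, and put $\beta=\varphi_g(q)^{d^l}\varphi_f(p)^{-cd^l}$. The
sequence $\beta^{d^n}$ converges to a non-zero fixed point of $x\mapsto x^d$. As this point
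is repelling, the sequence is eventually constant, and $\beta$ is a root of unity.
\end{proof}

By (1), equivalent pairs have Green values and heights in rational proportion,
\eqref{eq:height} holds for every automorphism of H\'enon type, and it is enough to prove
Theorems~\ref{tm:A}, \ref{tm:B} and~\ref{tm:C} for H\'enon maps.

\section{B\"ottcher functions and algebraic varieties}

\subsection{Invariant field extensions}

\begin{lemma}\label{lem:field}
Let $L_0\subset L$ be a finite extension of function fields of complex varieties, and let
$\tau:L\to L$ be a $\C$-embedding such that $\tau(L_0)=L_0$.
\begin{enumerate}
\item If $\xi\in L$ satisfies $\tau(\xi)=\xi^d$ with $d\ge2$, then $\xi$ is constant.
\item If $L_0=\C(x,y)$ and $\tau$ extends the pull-back by a H\'enon map, then $L=L_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $[\tau(L):L_0]=[L:L_0]$, so $\tau$ is an automorphism of $L$. In case (1), it
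follows that $\xi=\tau^{-n}(\xi)^{d^n}$ for all $n$. If $\xi\ne0$, its divisor on a normal
projective model of $L$ is divisible by every $d^n$. Hence this divisor is zero and $\xi$
is constant.

In case (2), the integral closure of $\C[x,y]$ in $L$ defines a finite normal cover of
$\C^2$, to which the H\'enon map lifts as an automorphism. The branch locus is therefore
invariant. It is empty or of pure dimension one by the Zariski--Nagata purity theorem, so
it is empty by Corollary~\ref{cor:nocurve}. A connected unramified cover of $\C^2$ is
trivial.
\end{proof}

\begin{corollary}\label{cor:transc}
Let $f_1,\dots,f_r$ be complex H\'enon maps of degree $d$, and let $n\in\Z^r$ be non-zero.
The function $\Phi=\prod_i\varphi_i(z_i)^{n_i}$ is not algebraic over $\C(z_1,\dots,z_r)$.
\end{corollary}

\begin{proof}
The pull-back by the product map acts on the meromorphic functions on $\prod V_i$. It is
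bijective on $\C(z_1,\dots,z_r)$, and it sends the non-constant function $\Phi$ to
$\Phi^d$. Apply Lemma~\ref{lem:field}~(1).
\end{proof}

\subsection{Relations that hold on a curve}

\begin{proposition}\label{prop:curve}
Let $f_1,f_2$ be H\'enon maps of degree $d$, and let $Y\subset\A^2\times\A^2$ be an
irreducible curve, all defined over an algebraically closed field $k\subset\C$. Suppose that
\[
\varphi_1(z_1)^a=c\,\varphi_2(z_2)^b
\]
on a non-empty open subset of $Y(\C)\cap(V_1\times V_2)$, where $a,b$ are positive integers
and $c\in\C^*$. Then neither $z_1$ nor $z_2$ is constant on $Y$, and $c\in k$.
\end{proposition}

Here and below, open sets are meant in the Euclidean topology. Taking $z_2$ constant, we
see in particular that \emph{$\varphi_1$ is never constant on an open piece of an algebraic
curve.} The proof uses the following fact, compare~\cite{BS}.

\begin{lemma}\label{lem:branch}
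Let $f$ be a complex H\'enon map, and let $z$ be a germ of meromorphic map
$(\C,0)\to\C^2$ with a pole at $0$. For $n$ large, $f^n\circ z$ tends to the point $s=t=0$.
In particular $G_f\circ z$ tends to infinity.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:curve}]
We work on the normalization $\tilde Y$ of $Y$, and put $g_i=G_{f_i}(z_i)$. Let $\Omega$ be
a connected component of $\{g_1>0,\ g_2>0\}$ meeting the given open set. Both functions are
harmonic on $\Omega$, so that
\[
a\,g_1=b\,g_2+\log|c|\quad\text{on }\overline\Omega~.
\]
Exchanging the indices if necessary, we may assume that $|c|\ge1$. Then $g_2$ vanishes on
$\partial\Omega$, and the function $g$ equal to $g_2$ on $\Omega$ and to $0$ elsewhere is
continuous and subharmonic on $\tilde Y$.

We claim that $g$ is unbounded. Otherwise it is constant, because $\tilde Y$ is a compact
Riemann surface with finitely many punctures. Then $\Omega=\tilde Y$ and both $g_1$ and
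$g_2$ are bounded. This contradicts Lemma~\ref{lem:branch} at any puncture.

There is thus a puncture $y_\infty$ near which $g_1$ and $g_2$ are unbounded on $\Omega$.
Both $z_1$ and $z_2$ have a pole there, so neither is constant. By Lemma~\ref{lem:branch},
some iterate of $F=(f_1,f_2)$ maps a punctured disk $D^*$ around $y_\infty$ into
$V_1\times V_2$. This disk meets $\Omega$, hence lies in it. Join it to the given open set
by a path in $\Omega$. For $n$ large, $F^n$ maps a neighborhood of this path into
$V_1\times V_2$ too, and analytic continuation yields
\[
\varphi_1(f_1^n(z_1))^a=c^{d^n}\varphi_2(f_2^n(z_2))^b\quad\text{on } D^*~.
\]
Since $\varphi_i/x$ tends to $1$ at $s=t=0$, the number $c^{d^n}$ is the value at $y_\infty$
of the rational function $x(f_1^n(z_1))^a/x(f_2^n(z_2))^b$. The puncture and the function
are defined over $k$, whence $c\in k$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:branch}]
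Let $m_j\in\Z\cup\{-\infty\}$ be the order of the pole of $x_j\circ z$. As $(x_j,x_{j-1})$
is a system of coordinates, $\max\{m_j,m_{j-1}\}>0$ for all $j$. If we had $m_{j-1}>m_j$
for all $j\ge0$, we would get an infinite decreasing sequence of positive integers. So
$m_j\ge m_{j-1}$ and $m_j>0$ for some $j$. By \eqref{eq:rec}, $m_{i+1}=d_{i+1}m_i>m_i>0$
for all $i\ge j$, which proves the lemma.
\end{proof}

\section{Degenerate orbits come from conjugacies}\label{sec:degenerate}

In this section, each of $f_1,\dots,f_r$ is a H\'enon map or a monic polynomial in one
variable. All of them are defined over $\Qb$ and have the same degree $d$, and $F$ denotes
their product, acting on $\A^N$. We fix escaping algebraic points $p_1,\dots,p_r$. A family
$(p_i)_{i\in I}$ is called \emph{free} if its forward orbit under $\prod_{i\in I}f_i$ is
Zariski dense. Since these maps are finite, freeness is not affected when we pass to an
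iterate, or move forward along the orbit.

\begin{theorem}\label{tm:degenerate}
Suppose that $(p_1,\dots,p_r)$ is not free, that all its proper subfamilies are free, and
that $f_1$ is a H\'enon map. Then $r=2$, the map $f_2$ is a H\'enon map, and the pairs
$(f_1,p_1)$ and $(f_2,p_2)$ are equivalent.
\end{theorem}

\begin{proof}
A single escaping point is free by Corollary~\ref{cor:dense}, so $r\ge2$.

\medskip

\noindent{\bf 1}. \emph{An invariant subvariety.}
Write $p=(p_1,\dots,p_r)$. The Zariski closures of the sets $\{F^k(p),\ k\ge n\}$ decrease
with $n$, and thus stabilize to some $X\neq\A^N$. We have $F(X)=X$, so $F$ permutes the
irreducible components of $X$. Replacing $p$ by a point of its orbit and $F$ by an iterate,
we get an irreducible subvariety $Z\ne\A^N$ over $\Qb$ such that $F(Z)=Z$ and
$p\in Z\cap\prod V_i$. These replacements do not change the equivalence classes of the
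pairs. By assumption, $Z$ dominates the product of any $r-1$ factors.

Choose a non-empty connected open subset $B$ of the smooth locus of $Z\cap\prod V_i$, on
which the projections to these products are all submersions.

\medskip

\noindent{\bf 2}. \emph{A multiplicative relation.}
No point of $B$ has a Zariski dense orbit. By Corollary~\ref{cor:dense}, the numbers
$G_{f_i}(z_i)$ are linearly dependent over $\Q$ for every $z\in B$. These functions are
real-analytic, so Baire's theorem provides a non-zero $n\in\Z^r$ such that
$\sum n_iG_{f_i}(z_i)$ vanishes identically on $B$. A holomorphic function of constant
modulus is constant, hence
\begin{equation}\label{eq:rel}
\prod_{i=1}^r\varphi_i(z_i)^{n_i}=\zeta\quad\text{on } B
\end{equation}
for some $\zeta\in\C^*$. No $n_i$ is zero, since any $r-1$ of the $z_i$ vary freely in an
open set. The $n_i$ do not all have the same sign, since $G_{f_i}>0$ on $V_i$.

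\medskip

\noindent{\bf 3}. \emph{We have $\dim Z=N-2$, and all $f_i$ are H\'enon maps.}
The projection that forgets $z_1$ maps $Z$ dominantly to $\A^{N-2}$. If $\dim Z>N-2$, any
point of $B$ lies on an algebraic curve in $Z$ along which only $z_1$ varies. By
\eqref{eq:rel}, $\varphi_1$ is constant on an open piece of this curve, which contradicts
Proposition~\ref{prop:curve}. So $\dim Z=N-2$. If some factor had dimension one, $Z$ could
not dominate the product of the other ones.

\medskip

\noindent{\bf 4}. \emph{We have $r=2$.}
Suppose that $r\ge3$. Changing the sign of $n$ and renumbering, we may assume that
$n_1>0>n_2$. Let $U$ be the image of $B$ in $\prod_{i\ge3}V_i$, which is open, and put
\[
c(w):=\zeta\prod_{i\ge3}\varphi_i(w_i)^{-n_i}\qquad\text{for } w\in U~.
\]
Fix $w\in U$, and let $k\subset\C$ be the algebraic closure of the field generated by its
coordinates. The fiber $Z_w\subset\A^2\times\A^2$ is defined over $k$, its components have
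dimension at least $2$, and it meets $B$. Its $k$-points are dense for the Euclidean
topology, so there is an irreducible curve $Y\subset Z_w$ defined over $k$ that meets $B$.
On $Y\cap B$ we have $\varphi_1^{n_1}=c(w)\varphi_2^{-n_2}$, and
Proposition~\ref{prop:curve} gives $c(w)\in k$.

For each $w\in U$ there is thus a non-zero polynomial $Q$ with rational coefficients such
that $Q(w,c(w))=0$. By Baire's theorem, a single $Q$ works on an open set. Hence $c$ is an
algebraic function of $w$, in contradiction with Corollary~\ref{cor:transc}.

\medskip

\noindent{\bf 5}. \emph{The surface $Z$ is a graph.}
Each projection makes $\C(Z)$ a finite extension of $\C(x,y)$, to which the corresponding
H\'enon map extends. By Lemma~\ref{lem:field}~(2), both projections are birational. So $Z$
is the graph of a birational map $\psi$, defined over $\Qb$, with
$\psi\circ f_1=f_2\circ\psi$. The set where $\psi$ fails to be a morphism to $\A^2$ is the
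union of the polar curves of its components. It is invariant under $f_1$, hence empty by
Corollary~\ref{cor:nocurve}. The same applies to $\psi^{-1}$. We conclude that $\psi$ is a
polynomial automorphism, and $\psi(p_1)=p_2$ because $p\in Z$.
\end{proof}

\section{Values of B\"ottcher functions at algebraic points}

\subsection{From an orbit to its Zariski closure}

The next statement is a version of the arguments of Nguyen~\cite[\S3]{Ng} and of the
algebraicity criterion of Xie~\cite{Xi}. We prove it in the form that we need.

\begin{proposition}\label{prop:alg}
Let $K\subset\C$ be a number field, and let $Z\subset\A^N$ be a geometrically irreducible
variety of dimension $k\ge1$ defined over $K$. Let $(w_n)$ be a Zariski dense family of
points of $Z(K)$, indexed by a set of positive integers. Let $\Theta\in K[[w]]$ be a power
series that converges near $0\in\C^N$. Suppose that there are $C>0$ and $d\geq2$ such that
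\[
h(w_n)\le Cd^n~,\qquad\|w_n\|\le\exp(-d^n/C)~,\qquad\Theta(w_n)=0
\]
for all large $n$. Then every neighborhood of $0$ contains a non-empty open subset of
$Z(\C)$ on which $\Theta$ vanishes.
\end{proposition}

\begin{proof}
The origin belongs to $Z$, and all analytic branches of $Z$ at this point have dimension
$k$. Suppose that $\Theta$ vanishes identically on none of them. Let $I\subset K[w]$ be the
ideal of $Z$, and $\mathfrak m$ the ideal of the origin. The local ring
$\C\{w\}/(I,\Theta)$ has dimension at most $k-1$. By the Hilbert--Samuel theorem, and since
$I$ and $\Theta$ are defined over $K$, there is a constant $C_1$ such that
\[
\dim_KK[[w]]/(I,\Theta,\mathfrak m^T)\le C_1T^{k-1}\qquad\text{for all } T\ge1~.
\]
On the other hand, the polynomials of degree at most $L$ span a subspace of $K[w]/I$ of
dimension at least $L^k/k!$.

Fix an integer $M>C^2[K:\Q]$. Choose $L$ so large that $L^k/k!>C_1(ML)^{k-1}$, and put
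$T=ML$. We get a polynomial $Q\in K[w]\setminus I$ of degree at most $L$ that lies in
$(I,\Theta,\mathfrak m^T)$. Truncating the cofactors, we may write $Q$ as the sum of an
element of $I$, of a polynomial multiple of $\Theta$, and of a convergent series of order at
least $T$. Therefore
\[
\log|Q(w_n)|\le-\frac{ML}C\,d^n+O(1)~.
\]
But $h(Q(w_n))\le LCd^n+O(1)$. So when $Q(w_n)\neq0$, Liouville's inequality gives
\[
\log|Q(w_n)|\ge-[K:\Q]\,LC\,d^n+O(1)~.
\]
By the choice of $M$, we have $Q(w_n)=0$ for all large $n$. These points are Zariski dense
in $Z$, so $Q\in I$, which is absurd.
\end{proof}

\subsection{Multiplicative independence}

\begin{theorem}\label{tm:mult}
Let $f_1,\dots,f_r$ be H\'enon maps and $f_{r+1},\dots,f_m$ monic polynomials in one
variable, all defined over $\Qb$ and of the same degree $d$. Let $p_i\in V_i$ be algebraic
points, and suppose that the pairs $(f_1,p_1),\dots,(f_r,p_r)$ are pairwise inequivalent. If
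\[
\prod_{i=1}^m\varphi_i(p_i)^{n_i}=1\qquad\text{with } n_i\in\Z~,
\]
then $n_1=\dots=n_r=0$.
\end{theorem}

\begin{proof}
Choose a maximal subset $J\subset\{r+1,\dots,m\}$ such that $(p_i)_{i\in J}$ is free, and
put $I=\{1,\dots,r\}\cup J$. We claim that $(p_i)_{i\in I}$ is free. Otherwise it has a
minimal subfamily which is not free. This subfamily is not indexed by a subset of $J$, so it
involves a H\'enon map. By Theorem~\ref{tm:degenerate} it consists of two equivalent pairs,
against our assumption.

We now use the coordinates $(s_i,t_i)$ for $i\le r$, and $s_i$ for $i>r$. Let $w_n$ be the
vector of these coordinates at the $n$-th point of the orbit of $(p_1,\dots,p_m)$. We have
$h(w_n)=O(d^n)$, because the maps have degree $d$. By Lemma~\ref{lem:escape}, and its
obvious analogue in one variable, $\|w_n\|\le\exp(-d^n/C)$ for some $C>0$ and all large $n$.
Raising our relation to the power $d^n$ shows that $\Theta(w_n)=0$, where
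\[
\Theta:=\prod_{n_i>0}u_i^{n_i}\prod_{n_i<0}s_i^{-n_i}
-\prod_{n_i<0}u_i^{-n_i}\prod_{n_i>0}s_i^{n_i}~.
\]
By \S\ref{sec:expansion}, this series has its coefficients in a number field.

Some irreducible component $Z$ of the Zariski closure of $\{w_n\}$ dominates the product of
the factors indexed by $I$. The points $w_n$ lying in $Z$ are Zariski dense in it, so
Proposition~\ref{prop:alg} applies. We obtain a non-empty open subset $B\subset Z(\C)$,
which we may take in the smooth locus and in $\prod V_i$, on which
\[
\prod_{i\le r}\varphi_i^{n_i}=\prod_{i>r}\varphi_i^{-n_i}~.
\]
For each $i\notin I$, the maximality of $J$ provides a non-zero polynomial $Q_i(s_J,s_i)$
vanishing on $Z$, where $s_J=(s_j)_{j\in J}$. Shrink $B$ so that the polynomials
$Q_i(s_J,\cdot)$ are non-zero at each of its points, and so that the projection to the
factors indexed by $I$ is a submersion on it.

Finally, fix a value of $s_J$ that is attained on $B$. On the corresponding slice of $B$,
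the right hand side above takes finitely many values, whereas $(z_1,\dots,z_r)$ covers an
open set. This forces $n_1=\dots=n_r=0$.
\end{proof}

\subsection{Proof of Theorems~\ref{tm:A} and~\ref{tm:B}}

Green values are invariant under complex conjugation of the pair, and heights under Galois
conjugation. The last sentence of Theorem~\ref{tm:B}, and the necessity of its conditions,
thus follow from Proposition~\ref{prop:conj}~(1).

\smallskip

We prove the sufficiency in (1). Suppose that $\sum_{i\le r}c_iG_{f_i}(p_i)\in\Lambda_d$
with $c_i\in\Q$. For $\alpha\in\Qb^*$ and a large integer $M$, the number $\log|\alpha|$ is
the difference between the values of the Green function of $x^d$ at $M\alpha$ and at $M$.
After clearing denominators, our relation therefore takes the form
\[
\sum_{i=1}^mc_i\,G_{f_i}(p_i)=0~,\qquad c_i\in\Z~,
\]
where for $i>r$ the map $f_i$ is a polynomial and $p_i$ is an escaping algebraic point. We
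conjugate these polynomials linearly so that they are monic, replace all maps by iterates
of the same degree, and move forward along the orbit so that $p_i\in V_i$. Then
\[
\prod_{i=1}^m\bigl(\varphi_{f_i}(p_i)\,\varphi_{\bar f_i}(\bar p_i)\bigr)^{c_i}=1~.
\]
Suppose that $i\le r$ and that $(f_i,p_i)$ is equivalent to its own complex conjugate. By
Proposition~\ref{prop:conj}~(2) we have
$\varphi_{f_i}(p_i)^a=\varphi_{\bar f_i}(\bar p_i)^b$, and comparing moduli gives $a=b$.
After raising the relation to a suitable power, we may thus replace the $i$-th factor by
$\varphi_{f_i}(p_i)^{2c_i}$. Once this is done for all such $i$, the pairs that remain are
pairwise inequivalent. Theorem~\ref{tm:mult} gives $c_1=\dots=c_r=0$.

\smallskip

For (2), let $K$ be a number field over which all pairs are defined, and suppose that
$\sum c_i\hh^+_{f_i}(p_i)\in\Lambda_d$. By \eqref{eq:height},
\[
\sum_i\sum_{\sigma:K\to\C}c_i\,G_{\sigma f_i}(\sigma p_i)\in\Lambda_d~.
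\]
Discard the Green values that are zero. Group the other ones in classes, putting two pairs
in the same class when they are equivalent up to complex conjugation. Within a class, all
values are positive rational multiples of one of them. By assumption, each class involves a
single index $i$, and each index occurs in some class. The coefficient of a class is thus a
positive multiple of the corresponding $c_i$, and it vanishes by (1). This proves
Theorem~\ref{tm:B}.

\smallskip

The same grouping shows that a non-empty sum of positive Green values, attached to pairs of
dynamical degree $d$, never lies in $\Lambda_d$. Apply \eqref{eq:height} to $f$, and then to
both $f$ and $f^{-1}$. We see that $\exp\hh^+_f(p)$, respectively $\exp\hh_f(p)$, is
algebraic if and only if all its Archimedean terms vanish. By Lemma~\ref{lem:escape}, this
is Theorem~\ref{tm:A}. \qed

\section{Algebraic points in the escaping set}

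We fix a H\'enon map $f$ of degree $d$ over $\Qb$. Its \emph{symmetries} are the polynomial
automorphisms $\psi$ that commute with some iterate of $f$ and satisfy $G_f\circ\psi=G_f$.
They form a group $\Sigma$, whose finiteness also follows from the work of Lamy~\cite{La}.
We need the following explicit description, which we prove at the end of the section.

\begin{lemma}\label{lem:sym}
Any $\psi\in\Sigma$ satisfies $x_j\circ\psi=\alpha_jx_j+\beta_j$ for all $j\in\Z$, where the
constants $\alpha_j,\beta_j$ are $2\nu$-periodic in $j$. Moreover $\alpha_0^{d^2-1}=1$, and
$\psi$ is determined by $\alpha_0$.
\end{lemma}

\subsection{Proof of Theorem~\ref{tm:C}}

Suppose that $(f,p)$ and $(f,q)$ are equivalent, and that $G_f(p)=G_f(q)>0$. Comparing
dynamical degrees, we see that the conjugacy $\psi$ commutes with an iterate of $f$. By
Proposition~\ref{prop:conj}~(1) it multiplies $G_f$ by a constant, which must be $1$. So
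$q=\psi(p)$ with $\psi\in\Sigma$.

\medskip

\noindent{\bf 1}. Let $p$ be an algebraic point of $\{G_f=c\}$. By Theorem~\ref{tm:B}~(1),
for any other such point $q$, the pair $(f,q)$ is equivalent to $(f,p)$ or to
$(\bar f,\bar p)$. The algebraic points of this level set thus form at most two orbits of
$\Sigma$, and $\Sigma$ has at most $d^2-1$ elements.

\medskip

\noindent{\bf 2}. On $V$, the foliation is given by the level curves of $\varphi$. Let $p,q$
be algebraic points on the same leaf. A high iterate of $f$ maps a path joining them in the
leaf into $V$, so we may assume that $p,q\in V$ and $\varphi(p)=\varphi(q)$. By
Theorem~\ref{tm:mult} the two pairs are equivalent, hence $q=\psi(p)$ with $\psi\in\Sigma$.
Then
\[
x(f^{2n}(q))=\alpha_0\,x(f^{2n}(p))+\beta_0~,
\]
while $x(f^{2n}(q))$ and $x(f^{2n}(p))$ are both asymptotic to $\varphi(p)^{d^{2n}}$. So
$\alpha_0=1$, the map $\psi$ is the identity, and $p=q$.

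\medskip

\noindent{\bf 3}. By \eqref{eq:phi} we have $\partial_x\varphi=u-s\,\partial_su-t\,\partial_tu$
and $\partial_y\varphi=\partial_tu$. Shrinking $\rho$, we may assume that $\partial_x\varphi$
does not vanish on $\Delta$. The ratio $\kappa:=\partial_y\varphi/\partial_x\varphi$ is then
a holomorphic function of $(s,t)$. It vanishes at the origin, and its Taylor coefficients
lie in a number field.

Suppose that the tangent line to the leaf at some algebraic point $p$ is defined over
$\Qb$. We may assume that $p\in V$. The tangent line at $f^n(p)$ is its image under
$Df^n(p)$, a product of matrices whose heights are $O(d^j)$ for $0\le j<n$. The numbers
$\kappa(f^n(p))$ therefore lie in a fixed number field, and have height $O(d^n)$. Let
$w_n\in\A^3$ be the value of $(s,t,\kappa)$ at $f^n(p)$. By Corollary~\ref{cor:dense}, some
component $Z$ of the Zariski closure of $\{w_n\}$ dominates the $(s,t)$-plane.
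Proposition~\ref{prop:alg} shows that an open subset of $Z$ lies in the graph of $\kappa$.
Hence $\kappa$ is algebraic over $\C(x,y)$.

The foliation is invariant, so $\kappa\circ f\in\C(x,y,\kappa)$, and $\kappa$ is a rational
function by Lemma~\ref{lem:field}~(2). This is excluded by a theorem of Brunella~\cite{Br},
and also by the following direct argument. Write $\kappa=R/Q$ with coprime polynomials, and
put $\omega=Q\,dx+R\,dy$. The polynomial forms $\omega$ and $f^*\omega$ are proportional and
have isolated zeros, so $f^*\omega=\lambda\omega$ with $\lambda\in\C^*$. On $V$ we have
\[
\omega=\chi\,\frac{d\varphi}\varphi\qquad\text{with}\quad
\chi=\frac{Q\,\varphi}{\partial_x\varphi}~,
\]
whence $\chi\circ f=(\lambda/d)\,\chi$. Thus $\chi$ grows at most exponentially along the
orbit of $p$. But $\partial_x\varphi$ tends to $1$ along this orbit, and $Q\varphi$ grows
doubly exponentially by Proposition~\ref{prop:growth}. This contradiction ends the proof.
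\qed

\begin{remark}
For $f(x,y)=(x^d-y,x)$, the group $\Sigma$ contains the maps $(\alpha x,\alpha^dy)$ with
$\alpha^{d^2-1}=1$, and $G_f$ is invariant under complex conjugation. Take an escaping
algebraic point $(x,y)$ with $x^{d^2-1}\notin\R$. Its level set contains $2(d^2-1)$
algebraic points.
\end{remark}

\subsection{Proof of Lemma~\ref{lem:sym}}

Let $\psi\in\Sigma$ commute with $f^m$. Applying Proposition~\ref{prop:growth} to the
equality $(Q\circ\psi)(f^{mn}(z))=Q(f^{mn}(\psi(z)))$, we get
$\deg_f(Q\circ\psi)=\deg_f(Q)$ for all $Q\ne0$.

Let $\deg^-$ be the function attached in the same way to the H\'enon map which is linearly
conjugate to $f^{-1}$, see \S\ref{sec:basics}. The same argument gives
$\deg^-(Q\circ\psi)=c\,\deg^-(Q)$ for a constant $c>0$, which is replaced by $1/c$ when
$\psi$ is replaced by $\psi^{-1}$. By Proposition~\ref{prop:growth}, $\deg^-$ is additive on
products, and its value on a sum of terms with distinct values is the largest of them. We
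have $\deg^-(x)=1/d_1$, and $\deg^-(x_j)=\deg_yx_j$ for $j<0$. So $\deg^-$ agrees with
$\deg_y$ on all combinations of standard monomials with $e_0=0$.

Since $\deg_f(y\circ\psi)=D_{-1}$, we can write $y\circ\psi=\alpha_{-1}y+R$, where
$\alpha_{-1}\neq0$ and $R$ is a combination of standard monomials with $e_0=e_{-1}=0$.
Either $R$ is constant or $\deg_yR\ge2$. It follows that $c=\deg^-(y\circ\psi)\ge1$. This
also applies to $\psi^{-1}$, so $c=1$ and $R$ is constant. Similarly
$x\circ\psi=\alpha_0x+R'$, where $R'$ is a combination of standard monomials with $e_0=0$.
As $\deg^-(x\circ\psi)=1/d_1<1$, the polynomial $R'$ is constant.

In the coordinates $(x_j,x_{j-1})$, the map $f$ is again a H\'enon map, obtained by
permuting the $H_i$ cyclically, and $\psi$ is one of its symmetries. Therefore
$x_j\circ\psi=\alpha_jx_j+\beta_j$ for all $j$. Substituting in \eqref{eq:rec} gives the
identity
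\[
\alpha_j\bigl(P_j(X)-a_jY\bigr)+\beta_j
=P_j(\alpha_{j-1}X+\beta_{j-1})-a_j(\alpha_{j-2}Y+\beta_{j-2})~.
\]
The coefficients of $Y$ and $X^{d_j}$ yield $\alpha_j=\alpha_{j-2}$ and
$\alpha_j=\alpha_{j-1}^{d_j}$. The coefficient of $X^{d_j-1}$ then expresses $\beta_{j-1}$
in terms of $\alpha_{j-1}$ and $P_j$. All the constants are thus $2\nu$-periodic and
determined by $\alpha_0$, and $\alpha_0=\alpha_{2\nu}=\alpha_0^{d^2}$. \qed

\section{An extension to higher dimensions}\label{sec:higher}

We end with a version of Theorem~\ref{tm:A} on $\A^N$, with coordinates $X_1,\dots,X_N$. Up
to a linear change of coordinates, it applies to the regular automorphisms that contract the
hyperplane at infinity to a point.

\begin{theorem}
Let $f$ be a polynomial automorphism of $\A^N$ of degree $d\ge2$, defined over a number
field $K$. Suppose that its first component contains the monomial $X_1^d$, and that the
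other ones have degree less than $d$. For $p\in\A^N(K)$, the exponential of
$\hh^+_f(p)=\lim d^{-n}h(f^n(p))$ is algebraic if and only if $G_{\sigma f}(\sigma p)=0$ for
all $\sigma:K\to\C$.
\end{theorem}

\begin{proof}
Enlarging $K$ and rescaling, we may assume that the coefficient of $X_1^d$ is $1$. At any
place we have $\log^+\|f(z)\|\le d\log^+\|z\|+O(1)$, so the limit defining the Green
function exists.

Put $s=1/X_1$ and $t=(X_2/X_1,\dots,X_N/X_1)$. Suppose that the Green function takes a value
$G>0$ at $p$, at some place. Then $\log\|f^{n+1}(p)\|\sim d^{n+1}G$, while the last $N-1$
coordinates of $f^{n+1}(p)$ have logarithm at most $(d-1)d^nG+o(d^n)$. So $s$ and $t$ are
bounded by $\exp(-d^n/C)$ at $f^n(p)$ for large $n$.

The formulas of \S\ref{sec:expansion} remain valid, except that we only know that
$A(0,0)=0$. This is enough. Indeed $A\circ f^n$ is divisible by $s^{d^{n-1}}$ for $n\ge1$,
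so \eqref{eq:phi} defines a B\"ottcher function with $u\in K[[s,t]]$. At a non-Archimedean
place where $G>0$, we have $|X_1\circ f|=|X_1|^d$ along the orbit after finitely many steps.
Hence \eqref{eq:height} holds, which proves one implication.

Conversely, suppose that $\exp\hh^+_f(p)$ is algebraic, and that the set $S$ of embeddings
with $G_{\sigma f}(\sigma p)>0$ is not empty. After moving $p$ forward along its orbit, we
may define
\[
\alpha:=\prod_{\sigma\in S}\varphi_{\sigma f}(\sigma p)~.
\]
This number is real, because $S$ is stable under complex conjugation. By
\eqref{eq:height} it is algebraic, and $|\alpha|>1$.

Let $F$ be the product of the maps $\sigma f$, for $\sigma\in S$, and of $\xi\mapsto\xi^d$.
As in the first step of the proof of Theorem~\ref{tm:degenerate}, there are an irreducible
variety $Z$ and an integer $m\ge1$ with $F^m(Z)=Z$, such that $Z$ contains an infinite and
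Zariski dense subset of the orbit of $((\sigma p)_\sigma,\alpha)$. Apply
Proposition~\ref{prop:alg} in the coordinates $((s_\sigma,t_\sigma)_\sigma,1/\xi)$ to the
series $\prod s_\sigma-\xi^{-1}\prod u_\sigma$. It shows that
$\xi=\prod\varphi_{\sigma f}$ on an open subset of $Z$.

The projection that forgets $\xi$ is therefore generically finite from $Z$ to the closure
$Z'$ of its image. As $F^m$ induces an automorphism of $Z'$, Lemma~\ref{lem:field}~(1) shows
that $\xi$ is constant on $Z$. This is absurd, since $\xi$ takes infinitely many of the
values $\alpha^{d^n}$ there.
\end{proof}

\begin{thebibliography}{JXZ}

\bibitem[BB]{BB} P.-G. Becker and W. Bergweiler,
\emph{Transcendency of local conjugacies in complex dynamics and transcendency of their
values}, Manuscripta Math. \textbf{81} (1993), 329--337.

\bibitem[BD]{BD} M. Baker and L. DeMarco,
\emph{Special curves and postcritically finite polynomials},
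Forum Math. Pi \textbf{1} (2013), e3.

\bibitem[Br]{Br} M. Brunella,
\emph{Minimal models of foliated algebraic surfaces},
Bull. Soc. Math. France \textbf{127} (1999), 289--305.

\bibitem[BS]{BS} E. Bedford and J. Smillie,
\emph{Polynomial diffeomorphisms of $\C^2$: currents, equilibrium measure and
hyperbolicity}, Invent. Math. \textbf{103} (1991), 69--99.

\bibitem[DF]{DF} R. Dujardin and C. Favre,
\emph{The dynamical Manin--Mumford problem for plane polynomial automorphisms},
J. Eur. Math. Soc. \textbf{19} (2017), 3421--3465.

\bibitem[FG]{FG} C. Favre and T. Gauthier,
\emph{Classification of special curves in the space of cubic polynomials},
Int. Math. Res. Not. (2018), 362--411.

\bibitem[FJ]{FJ} C. Favre and M. Jonsson,
\emph{Eigenvaluations}, Ann. Sci. \'Ec. Norm. Sup. \textbf{40} (2007), 309--349.

\bibitem[FM]{FM} S. Friedland and J. Milnor,
\emph{Dynamical properties of plane polynomial automorphisms},
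Ergodic Theory Dynam. Systems \textbf{9} (1989), 67--99.

\bibitem[GZ]{GZ} T. Gauthier and Y. Zhang,
\emph{The dynamical Manin--Mumford conjecture for automorphisms of H\'enon type},
arXiv:2611.28843.

\bibitem[HO]{HO} J. H. Hubbard and R. W. Oberste-Vorth,
\emph{H\'enon mappings in the complex domain I: the global topology of dynamical space},
Publ. Math. IH\'ES \textbf{79} (1994), 5--46.

\bibitem[In]{In} P. Ingram,
\emph{Canonical heights for H\'enon maps},
Proc. Lond. Math. Soc. \textbf{108} (2014), 780--808.

\bibitem[JXZ]{JXZ} Z. Ji, J. Xie and G.-R. Zhang,
\emph{Rigidity of Lyapunov exponents for polynomials}, arXiv:2603.21179.

\bibitem[Ka]{Ka} S. Kawaguchi,
\emph{Canonical height functions for affine plane automorphisms},
Math. Ann. \textbf{335} (2006), 285--310.

\bibitem[La]{La} S. Lamy,
\emph{L'alternative de Tits pour $\mathrm{Aut}[\C^2]$},
J. Algebra \textbf{239} (2001), 413--437.

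\bibitem[MS]{MS} A. Medvedev and T. Scanlon,
\emph{Invariant varieties for polynomial dynamical systems},
Ann. of Math. \textbf{179} (2014), 81--177.

\bibitem[Ng]{Ng} K. D. Nguyen,
\emph{Transcendence of polynomial canonical heights},
Math. Ann. \textbf{387} (2023); arXiv:2112.14937.

\bibitem[Si]{Si} J. H. Silverman,
\emph{Geometric and arithmetic properties of the H\'enon map},
Math. Z. \textbf{215} (1994), 237--250.

\bibitem[Xi]{Xi} J. Xie,
\emph{Algebraicity criteria, invariant subvarieties and transcendence problems from
arithmetic dynamics}, Peking Math. J. \textbf{7} (2024); arXiv:2202.09032.

\end{thebibliography}

\end{document}
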